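\documentclass[11pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
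\newcommand{\Ld}{\Lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\ca}{C*-algebra}

\begin{document}

\title[Tensor Products and Opposite Algebras]{Tensor Products of
 Simple Nuclear C*-Algebras:
 Opposite Algebras, Stable Rank, and Uniqueness of Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the tensor product of two infinite dimensional
simple separable unital nuclear \ca{s} need not absorb the Jiang-Su algebra,
can have infinite stable rank,
and need not be isomorphic to its opposite algebra.
More precisely, we construct simple unital AH~algebras $V_1, V_2, \ldots$,
each with a unique tracial state, with the following property.
Every finite or infinite tensor product of copies of the algebras
$V_j$ and $V_j^{\op}$, with bounded multiplicities,
has infinite stable rank,
and determines how many copies of each $V_j$ and of each $V_j^{\op}$ were used.
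These numbers are even determined by its first order theory.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec_Intro}

Neither the Elliott invariant nor the Cuntz semigroup
can tell a \ca{} from its opposite.
An algebra which is not isomorphic to its opposite
is therefore out of reach of any classification by these invariants.
In particular, it can't be simple, separable, unital, and nuclear,
absorb the Jiang-Su algebra~$\cZ$,
and satisfy the Universal Coefficient Theorem.
(See Corollary~D of~\cite{CETWW}.)
Connes found the first factors not isomorphic to their opposites~\cite{Cn},
and Phillips the first simple separable \ca~\cite{Ph2}.
Phillips and Viola \cite{PhV1, PhV2} gave exact examples
which absorb~$\cZ$ and satisfy the Universal Coefficient Theorem,
and asked for a nuclear example (Question~7.5 of~\cite{PhV2}).
Farah and Hirshberg~\cite{FH} obtained nonseparable nuclear examples
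from the diamond principle.
An equivariant form of the phenomenon appears in~\cite{DHP}.

Tensor products tend to remove pathologies of this kind.
By a theorem of Kirchberg (Theorem 4.1.10 of~\cite{Rr1}),
the minimal tensor product of two simple \ca{s} not of type~I
is purely infinite as soon as one of them is not stably finite.
If the factors are also separable and nuclear,
the product absorbs~$\cZ$.
On the finite side, Dadarlat and Toms~\cite{DT} proved
that the infinite tensor power of an infinite dimensional
simple unital AH~algebra absorbs~$\cZ$.
This has recently been extended to all separable unital \ca{s}
without characters~\cite{OAI}.
Robert and R{\o}rdam (Section~7 of~\cite{RR}) showed,
using homogeneous factors,
that powers can't be replaced by arbitrary products here.
It is natural to ask whether Kirchberg's theorem has a stably finite analog:
must the tensor product of two infinite dimensional
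\emph{simple} nuclear \ca{s} absorb~$\cZ$?
If it is finite, must it at least have stable rank one?
We know of no earlier counterexample to either statement.

The purpose of this paper is to show that both statements are false,
and that tensor products of simple nuclear \ca{s}
can instead be very rigid.
We construct simple unital AH~algebras $V_1, V_2, \ldots$,
each with a unique tracial state.
For bounded sequences $m = (m_j)$ and $n = (n_j)$ of nonnegative integers,
not both zero, set
\begin{equation}\label{Eq_Amn}
A (m, n) = \bigotimes_{j = 1}^{\infty}
   \Bigl( V_j^{\otimes m_j} \otimes (V_j^{\op})^{\otimes n_j} \Bigr).
\end{equation}
We prove (Theorem~\ref{T_Main}) that every $A (m, n)$ has infinite stable rank,
and that $A (m, n) \cong A (m', n')$ only if $m = m'$ and $n = n'$.
The same conclusion follows if each of the two algebras
merely embeds unitally in an ultrapower of the other.
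If $m \neq n$, there is no unital homomorphism from $A (m, n)$
to any ultrapower of its opposite.

For example, take $V = V_1$.
The algebras $V^{\otimes m} \otimes (V^{\op})^{\otimes n}$
are pairwise nonisomorphic and none of them absorbs~$\cZ$,
although $V^{\otimes \infty}$ is classifiable.
The algebra $\bigotimes_j V_j$ is an infinite tensor product
of infinite dimensional simple nuclear \ca{s}
which is not isomorphic to its opposite.
The case of a single factor answers Question~7.5 of~\cite{PhV2},
but our subject is the persistence of the asymmetry under tensor products.
The uniqueness of the factors is reminiscent of the theorem of
Ozawa and Popa for $\mathrm{II}_1$~factors~\cite{OP},
although we prove it only within the family~(\ref{Eq_Amn}).

The inductive systems are variants of Villadsen's second construction~\cite{Vl},
in which point evaluations are twisted by line bundles on projective spaces.
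For other recent uses of that construction, see \cite{ELN} and~\cite{Tm}.
The failure of stable rank one comes from Villadsen's Chern class argument,
run with much larger projective spaces.
The rigidity needs more, since we must rule out homomorphisms
whose effect on K-theory is unknown.
We attach a polynomial to each projection in the target,
and separate its roots according to the twisting line bundles.
This is a finite dimensional imitation of localization
in equivariant cohomology~\cite{AB},
carried out by an ultraproduct argument of the kind used in~\cite{BDLD}.
What remains is a homomorphism between the cohomology rings of two tori,
with coefficients in a field in which $- 1$ is not a square,
and linear algebra finishes the proof.
Characteristic classes were used to distinguish
continuous trace algebras from their opposites in~\cite{Ph1},
and obstructions to homomorphisms between homogeneous algebras
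are studied in~\cite{HP}.
A condition that $- 1$ is not a square
also drives the quite different proof in~\cite{PhV2}.

Our algebras satisfy the Universal Coefficient Theorem
and do not absorb~$\cZ$.
We have not been able to decide whether a simple separable nuclear \ca{}
which does absorb~$\cZ$ must be isomorphic to its opposite,
nor to produce examples with real rank zero.

Section~\ref{Sec_Prelim} collects facts about vector bundles and polynomials.
Section~\ref{Sec_Formal} introduces formal representations,
which record the effect of a homomorphism on Chern polynomials,
and shows how to split them.
The algebras are constructed in Section~\ref{Sec_Constr}.
Section~\ref{Sec_Main} contains the obstruction
and the choice of the dimensions of the projective spaces.
The main results are proved in Section~\ref{Sec_NotIsoOpp},
and Section~\ref{Sec_Probs} lists some questions.

All spaces are connected finite complexes, vector bundles are complex,
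and cohomology has rational coefficients.
Pullbacks along coordinate projections are suppressed.
The circle is denoted by~$\TT$.

\section{Preliminaries}\label{Sec_Prelim}

\begin{notation}\label{N_End}
For a nonzero Hermitian vector bundle $\xi$ over~$X$,
let $\End (\xi)$ be the \ca{} of its continuous endomorphisms.
For any space~$S$, we identify Murray-von Neumann equivalence classes
of projections in $M_{\infty} (C (S) \otimes \End (\xi))$
with isomorphism classes of vector bundles over $S \times X$,
so that the unit corresponds to~$\xi$.
Accordingly, $K_* (\End (\xi)) = K^* (X)$.
Set $\xi^{(1)} = \xi$ and let $\xi^{(- 1)}$ be the dual bundle.
For a \ca~$A$, set $A^{(1)} = A$ and $A^{(- 1)} = A^{\op}$.
Transposition gives $\End (\xi)^{(\ep)} \cong \End (\xi^{(\ep)})$.
\end{notation}

We use two standard facts without comment.
For a torus, the Chern character is a ring isomorphism from K-theory
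onto integral cohomology.
If $X$ has dimension~$d$, every element of $K^0 (X)$
of rank at least $d / 2$ is the class of a vector bundle
(Chapter~9 of~\cite{Hs}).

A \emph{superalgebra} will mean a nonzero unital $\Z / 2 \Z$-graded
$\Q$-algebra which is commutative in the graded sense.
The even part of $\Ld$ is denoted by~$\Ld_0$.
Homomorphisms of superalgebras are unital and preserve parity.
Cohomology rings are regarded as superalgebras,
so homomorphisms between them need not preserve degrees.

\begin{definition}\label{D_eP}
Let $R$ be a commutative $\Q$-algebra and let $P \in R [z]$ be monic.
Let $p_i \in R$ be the $i$-th power sum of the roots of~$P$,
defined by Newton's identities, with $p_0 = \deg (P)$.
Set
\[
e_P (u) = \sum_{i = 0}^{\infty} \frac{p_i u^i}{i!} \in R [[u]].
\]
\end{definition}

The series $e_P$ determines~$P$, we have $e_{P Q} = e_P + e_Q$,
and the series associated with $P (z - \lambda)$ is $e^{\lambda u} e_P (u)$.

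\begin{definition}\label{D_Chern}
For $G \in K^0 (X)$ of rank~$g$, the \emph{Chern polynomial} of~$G$
is the Laurent polynomial
\[
\chi_G (z) = \sum_{i \geq 0} (- 1)^i c_i (G) z^{g - i}.
\]
We also write $\ch_u (G) = \sum_i \ch_i (G) u^i$,
where $\ch_i (G) \in H^{2 i} (X)$ is the component of the Chern character.
\end{definition}

We have $\chi_{G + G'} = \chi_G \chi_{G'}$,
and $\chi_{G \cdot [L]} (z) = \chi_G (z - c_1 (L))$ for a line bundle~$L$.
If $E$ is a vector bundle, then $\chi_E$ is a monic polynomial,
and $e_{\chi_E} = \ch_u (E)$.

\begin{lemma}\label{L_Hensel}
Let $F$ be a field of characteristic zero,
and let $R = F \oplus \mathfrak{m}$ be a commutative $F$-algebra
in which $\mathfrak{m}$ is a nilpotent ideal.
Call a monic polynomial over $R$ \emph{distinguished}
if all its other coefficients are in~$\mathfrak{m}$.
Let $\lambda_1, \ldots, \lambda_s \in F$ be distinct,
let $U_1, \ldots, U_s$ be distinguished,
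and let $P$ be a monic divisor of $\prod_r U_r (z - \lambda_r)$.
Then there are unique distinguished polynomials $P_1, \ldots, P_s$
such that $P (z) = \prod_r P_r (z - \lambda_r)$.
Moreover, $P_r$ divides~$U_r$, the series $e_{P_r}$ is a polynomial,
and $e_P (u) = \sum_r e^{\lambda_r u} e_{P_r} (u)$.
\end{lemma}

\begin{proof}
Modulo~$\mathfrak{m}$, the polynomial $P$ is a product
of powers of the polynomials $z - \lambda_r$.
Hensel's Lemma gives existence and uniqueness of the factorization.
Factoring the complementary divisor as well, and using uniqueness,
we see that $P_r$ divides~$U_r$.
The $i$-th power sum of a distinguished polynomial of degree $k > 0$
is a combination of products of at least $i / k$ elements of~$\mathfrak{m}$,
so vanishes for large~$i$.
The last formula follows from the remarks after Definition~\ref{D_eP}.
\end{proof}

\begin{definition}\label{D_Adm}
A field is \emph{admissible} if it has characteristic zero
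and $- 1$ is not a square in it.
\end{definition}

The field $\Q$ is admissible, and so are ultraproducts of admissible fields.
If $F$ is admissible, so is the Laurent series field $F ((y))$,
since a square root of $- 1$ in it
would be a power series whose constant term is a square root of~$- 1$.

\begin{remark}\label{R_Ultra}
Let $A$ be a unital \ca{} and let $\mathcal{U}$ be an ultrafilter on any set.
The ultrapower $A^{\mathcal{U}}$ is the direct limit
of the algebras $\ell^{\infty} (J, A)$, for $J \in \mathcal{U}$,
under the restriction maps.
Elementarily equivalent unital \ca{s} have isomorphic ultrapowers
(Theorem~5.7 of~\cite{BBHU}),
so each embeds unitally in an ultrapower of the other.
\end{remark}

\section{Formal representations}\label{Sec_Formal}

Throughout this section, $W$ and $S$ are two copies of a torus $\TT^d$,
with $d \geq 1$, and $\om$ is a nonzero vector bundle over~$W$.
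Let $a_1, \ldots, a_d$ and $t_1, \ldots, t_d$
be the standard bases of $H^1 (W)$ and $H^1 (S)$.
For $I \subseteq \{ 1, \ldots, d \}$,
let $a_I$ and $t_I$ be the corresponding products, taken in increasing order.
For a vector bundle $E$ over $S \times W$,
define $x_I (E) \in H^* (W)$ by
\[
\ch (E) = \sum_I t_I \otimes x_I (E).
\]

\begin{definition}\label{D_Test}
A \emph{test set} for $\om$ is a set $\cT$ of isomorphism classes
of vector bundles over $S \times W$ such that:
\begin{enumerate}
\item\label{D_Test_1}
$\cT$ contains $\om$ and the trivial line bundle.
\item\label{D_Test_2}
For every $I \neq \varnothing$, there is a bundle in $\cT$
whose Chern character has the form $m + a_I$ if $| I |$ is even,
and $m + t_1 a_I$ if $| I |$ is odd, with $m \in \Z$.
\item\label{D_Test_3}
For every $E \in \cT$, there are $E' \in \cT$ and $M$
such that $E \oplus E' \cong \om^{\oplus M}$.
\end{enumerate}
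\end{definition}

Every finite set of bundles is contained in a finite test set.
The set of all bundles is a countable test set.

\begin{definition}\label{D_Formal}
Let $\cT$ be a test set and let $\Ld$ be a superalgebra.
A \emph{formal representation} of $\cT$ over $\Ld$
is a parity preserving $\Q$-linear map
$\Theta \colon H^* (W) \to \Ld [[u]]$
such that, for every $E \in \cT$, the series
\[
\Theta_E = \sum_I u^{\lceil | I | / 2 \rceil} \, t_I \otimes \Theta (x_I (E))
\]
is equal to $e_{P_E}$ for a monic polynomial $P_E$
over $(H^* (S) \otimes \Ld)_0$.
We say that $\Theta$ is \emph{nontrivial} if $\deg (P_{\om}) > 0$.
For a monic polynomial $U \in \Ld_0 [z]$,
we say that $\Theta$ \emph{lies under~$U$} if $P_{\om}$ divides~$U$.
It is \emph{$K$-full for~$U$} if, in addition, $U$ divides $P_{\om}^K$.
\end{definition}

The polynomials $P_E$ are unique,
and $P_{\om}$ has coefficients in~$\Ld_0$.
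If $E \oplus E' \cong \om^{\oplus M}$, with $E, E' \in \cT$, then
\begin{equation}\label{Eq_Compl}
P_E P_{E'} = P_{\om}^M.
\end{equation}
A homomorphism $\Ld \to \Ld'$ carries formal representations
to formal representations, and preserves the three properties just defined
when $U$ is replaced by its image.

Formal representations come from \ca{s} in the following way.
For any \ca~$D$, the external product is a natural isomorphism
$K^* (S) \otimes K_* (D) \cong K_* (C (S) \otimes D)$,
which we treat as an identification.

\begin{definition}\label{D_Config}
Let $\cT$ be a finite test set, let $K \geq 1$, and let $D$ be a unital \ca.
A \emph{$(\cT, K)$-configuration} in~$D$
consists of a graded homomorphism $\theta \colon K^* (W) \to K_* (D)$
and projections $p_E \in M_{\infty} (C (S) \otimes D)$, for $E \in \cT$,
such that
\[
[p_E] = (\id \otimes \theta) ([E]) \quad {\mbox{for $E \in \cT$}},
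\qquad {\mbox{and}} \qquad
p_{\om} \precsim 1 \precsim p_{\om}^{\oplus K}.
\]
\end{definition}

\begin{lemma}\label{L_Config}
Let $\cT$ be a finite test set and let $K \geq 1$.
\begin{enumerate}
\item\label{L_Config_1}
Unital homomorphisms carry $(\cT, K)$-configurations
to $(\cT, K)$-configurations.
\item\label{L_Config_2}
If the direct limit of a system with unital maps
has a $(\cT, K)$-configuration,
then so do all sufficiently late terms of the system.
\item\label{L_Config_3}
If an ultrapower of $D$ has a $(\cT, K)$-configuration, then so does~$D$.
\item\label{L_Config_4}
If $\xi$ is a bundle over $X$
and $\End (\xi)$ has a $(\cT, K)$-configuration,
then there is a formal representation of $\cT$ over $H^* (X)$
which is $K$-full for~$\chi_{\xi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(\ref{L_Config_1}) is clear.
For~(\ref{L_Config_2}), the group $K^* (W)$ is finitely generated and free,
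so $\theta$ lifts to some term of the system.
So do the finitely many projections, up to equivalence.
The finitely many equalities in K-theory and the two subequivalences
then hold in all sufficiently late terms.
For~(\ref{L_Config_3}), use Remark~\ref{R_Ultra} and~(\ref{L_Config_2})
to get a configuration in some $\ell^{\infty} (J, D)$,
and evaluate at a point of~$J$.

We prove~(\ref{L_Config_4}).
Via the Chern character, $\theta$ gives a parity preserving linear map
$H^* (W) \to H^* (X)$.
Let $\theta_i (x)$ be the component in $H^i (X)$ of the image of~$x$, and set
$\Theta (x) = \sum_i u^{\lfloor i / 2 \rfloor} \theta_i (x)$.
Let $\widetilde{E}$ be the bundle over $S \times X$ corresponding to~$p_E$.
Since the Chern character is multiplicative,
$\ch (\widetilde{E}) = \sum_{I, i} t_I \otimes \theta_i (x_I (E))$.
Only terms in which $i$ and $| I |$ have the same parity occur, and for these
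$\lceil | I | / 2 \rceil + \lfloor i / 2 \rfloor = (| I | + i) / 2$.
Therefore $\Theta_E = \ch_u (\widetilde{E})$,
and we can take $P_E = \chi_{\widetilde{E}}$.
The bundle $\widetilde{\om}$ is a summand in~$\xi$,
and $\xi$ is a summand in $\widetilde{\om}^{\oplus K}$.
This gives the two divisibility relations.
\end{proof}

The next proposition is the tool for removing projective spaces.
The variable $y$ in it has even parity.

\begin{proposition}\label{P_Split}
Let $X$ be a space, set $\Ld = H^* (X)$,
let $U_1, \ldots, U_s$ be the Chern polynomials of vector bundles over~$X$,
and let $w_1, \ldots, w_s$ be distinct integers.
Set
\[
U (z) = \prod_{r = 1}^s U_r (z - w_r y) \in \Ld_0 [y] [z].
\]
Let $\cT_1 \subseteq \cT_2 \subseteq \cdots$ be test sets, with union~$\cT$.
Suppose that for every $N$ there are an admissible field $F_N$
and a nontrivial formal representation $\Theta^{(N)}$ of $\cT_N$
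over $(\Ld \otimes F_N) [y] / (y^{N + 1})$ which lies under~$U$.
Then there are an admissible field~$F$
and formal representations $\Theta_1, \ldots, \Theta_s$
of $\cT$ over $\Ld \otimes F$, at least one of them nontrivial,
such that $\Theta_r$ lies under $U_r$ for all~$r$.
If every $\Theta^{(N)}$ is $K$-full for~$U$,
then we may take every $\Theta_r$ to be $K$-full for~$U_r$.
\end{proposition}

\begin{proof}
We first let $N$ go to infinity.
Fix a free ultrafilter on the positive integers,
and let $F_{\infty}$ be the ultraproduct of the fields~$F_N$.
Let $P_E^{(N)}$ be the polynomials belonging to~$\Theta^{(N)}$.
For fixed $E \in \cT$, these are defined for all large~$N$,
and by~(\ref{Eq_Compl}) their degrees are bounded.
So the degree is constant on a set in the ultrafilter.
Choose a homogeneous basis of~$\Ld$,
and expand $\Theta^{(N)} (a_I)$ and $P_E^{(N)}$
in this basis, the elements $t_J$, and the powers of $y$, $u$, and~$z$.
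Each coordinate is a sequence of elements of the fields~$F_N$,
defined for large~$N$, so gives an element of~$F_{\infty}$.
In this way we obtain a linear map
$\Theta \colon H^* (W) \to (\Ld \otimes F_{\infty} [[y]]) [[u]]$
and monic polynomials~$P_E$.

Each coordinate of the identity $\Theta_E = e_{P_E}$
is a polynomial equation over~$\Q$
in finitely many of the coordinates just described.
It holds for the $N$-th terms for all $N$ in a set in the ultrafilter,
so it holds in~$F_{\infty}$.
The same applies to divisibility by a monic polynomial,
which is the vanishing of a remainder.
Set $F = F_{\infty} ((y))$.
Then $F$ is admissible, and $\Theta$ is a nontrivial formal representation
of $\cT$ over $\Ld \otimes F$ which lies under~$U$.
It is $K$-full if all the $\Theta^{(N)}$ are.

The elements $\lambda_r = w_r y$ of $F$ are distinct.
By~(\ref{Eq_Compl}), each $P_E$ divides a power of~$U$.
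Lemma~\ref{L_Hensel}, applied to $R = (H^* (S) \otimes \Ld \otimes F)_0$,
gives distinguished polynomials $P_{E, r}$ such that
\begin{equation}\label{Eq_ExpPoly}
P_E (z) = \prod_r P_{E, r} (z - \lambda_r)
\qquad {\mbox{and}} \qquad
\Theta_E = \sum_r e^{\lambda_r u} e_{P_{E, r}} (u).
\end{equation}
The series $e^{\lambda_r u}$ are linearly independent over $F [u]$.
So the sum
\[
\mathcal{E} = \sum_r e^{\lambda_r u} (\Ld \otimes F) [u]
\]
is direct.

We claim that $\Theta$ takes values in~$\mathcal{E}$.
For $\Theta (1)$, and for $\Theta (a_I)$ with $| I |$ even,
apply~(\ref{Eq_ExpPoly}) to the bundles in parts
(\ref{D_Test_1}) and~(\ref{D_Test_2}) of Definition~\ref{D_Test}.
If $| I |$ is odd, choose $E \in \cT$ with $\ch (E) = m + t_1 a_I$.
The coefficient of $t_1$ in $\Theta_E$ is $u \Theta (a_I)$.
The constant term of each $e_{P_{E, r}}$ is an integer,
so the coefficient of $t_1$ in it is a polynomial divisible by~$u$.
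Thus $\Theta (a_I) \in \mathcal{E}$, proving the claim.

We can therefore define parity preserving linear maps
$\Theta_r \colon H^* (W) \to (\Ld \otimes F) [u]$
by $\Theta (x) = \sum_r e^{\lambda_r u} \Theta_r (x)$.
Comparing the coefficients of $e^{\lambda_r u}$ in~(\ref{Eq_ExpPoly})
gives $(\Theta_r)_E = e_{P_{E, r}}$.
So $\Theta_r$ is a formal representation.
Since $\sum_r \deg (P_{\om, r}) = \deg (P_{\om}) > 0$,
one of the $\Theta_r$ is nontrivial.
Lemma~\ref{L_Hensel} shows that $P_{\om, r}$ divides~$U_r$.
If $U$ divides $P_{\om}^K$,
it also shows that $U_r$ divides $P_{\om, r}^K$.
\end{proof}

The smallest nontrivial formal representations are multiplicative.
This is where it matters that $W$ is a torus.

\begin{lemma}\label{L_Mult}
Let $\Theta$ be a formal representation, over a superalgebra~$\Ld$,
of the set of all vector bundles over $S \times W$.
Then $\deg (P_{\om}) = k \cdot \rank (\om)$ for some integer $k \geq 0$.
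If $k = 1$, then there are $\ell \in \Ld_0$
and a homomorphism $\varphi \colon H^* (W) \to \Ld$ such that
\[
e_{P_{\om}} (u) = e^{\ell u} \varphi (\ch_u (\om)).
\]
\end{lemma}

\begin{proof}
For $x \in H^* (W)$, let $\delta (x)$ be the constant term of $\Theta (x)$.
Then $\deg (P_E) = \delta (x_{\varnothing} (E))$ for every~$E$.
In particular, $k = \delta (1)$ is a nonnegative integer.
Let $I$ be nonempty, with $| I |$ even.
For every $n \in \Z$ there is a bundle over $W$
with Chern character $d + n a_I$.
So $d k + n \delta (a_I)$ is a nonnegative integer for every $n \in \Z$,
whence
\begin{equation}\label{Eq_Delta0}
\delta (a_I) = 0.
\end{equation}
The first statement follows.

Suppose that $k = 1$.
Let $E$ be the line bundle with $c_1 (E) = \sum_i t_i a_i$.
Then $\ch (E) = \sum_I \sigma_I t_I a_I$,
with $\sigma_I = (- 1)^{| I | (| I | - 1) / 2}$.
The polynomial $P_E$ has degree one,
say $P_E (z) = z - v$ with $v = \sum_I t_I \otimes v_I$.
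Thus
\begin{equation}\label{Eq_Poinc}
e^{v u} = \sum_I \sigma_I u^{\lceil | I | / 2 \rceil} \, t_I \otimes \Theta (a_I).
\end{equation}
Compare the coefficients of~$u$.
We get $v_I = 0$ if $| I | \geq 3$,
and, by~(\ref{Eq_Delta0}), also if $| I | = 2$.
So $v = \ell + \sum_i t_i b_i$,
with $\ell \in \Ld_0$ and with $b_1, \ldots, b_d \in \Ld$ odd.
Let $\varphi$ be the homomorphism such that $\varphi (a_i) = b_i$.
Then
\[
e^{v u} = e^{\ell u} \sum_I \sigma_I u^{| I |} \, t_I \otimes \varphi (a_I).
\]
Comparison with~(\ref{Eq_Poinc}) gives
$\Theta (a_I) = u^{| I | / 2} e^{\ell u} \varphi (a_I)$ for even~$| I |$.
Since $e_{P_{\om}} = \Theta (\ch (\om))$, the result follows.
\end{proof}

\section{The construction}\label{Sec_Constr}

The asymmetry of our algebras is carried by the following bundles.

\begin{definition}\label{D_Eta}
For $j \geq 1$, set
\[
T_j = \TT^{6 j - 5} \times \TT^{6 j - 3} \times \TT^{6 j - 1}.
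\]
Let $\alpha_j, \beta_j, \gamma_j \in H^* (T_j)$
be the fundamental classes of the three factors.
Since $\dim (T_j) = 18 j - 9$, we can choose a vector bundle $\eta_j$
over~$T_j$ with
\[
\ch (\eta_j) = 9 j + \alpha_j \beta_j + \alpha_j \gamma_j + \beta_j \gamma_j.
\]
\end{definition}

The product of any two of the last three terms is zero,
and so is the square of each of them.
For $\ep = \pm 1$, we therefore have
\begin{equation}\label{Eq_Log}
\log \left( \frac{\ch_u (\eta_j^{(\ep)})}{9 j} \right)
 = \frac{1}{9 j} \Bigl( u^{6 j - 4} \alpha_j \beta_j
   + \ep u^{6 j - 3} \alpha_j \gamma_j + u^{6 j - 2} \beta_j \gamma_j \Bigr).
\end{equation}
The exponents of $u$ here are at least~$2$,
and those belonging to different values of $j$ are different.

The construction depends on positive integers $N_1, N_2, \ldots$,
which will be chosen in Proposition~\ref{P_Choice}.
Let $L_n$ be the tautological line bundle over $\CP^{N_n}$.

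\begin{definition}\label{D_V}
Let $j \geq 1$.
For $0 \leq n < j$, let $X_{j, n}$ be a point
and let $\xi_{j, n}$ be the trivial line bundle.
For $n \geq j$, with $r = \rank (\xi_{j, n - 1}) = (9 j + 1)^{n - j}$, set
\[
X_{j, n} = X_{j, n - 1} \times T_j \times \CP^{N_n}
\qquad {\mbox{and}} \qquad
\xi_{j, n} = \xi_{j, n - 1} \oplus (\C^r \otimes \eta_j \otimes L_n).
\]
Choose base points $x_{j, n} \in X_{j, n}$ such that, for every~$k$,
the images in $X_{j, k}$ of the points $x_{j, n}$, for $n \geq k$, are dense.
For $n \geq j$, identify the fiber of $\xi_{j, n - 1}$
at $x_{j, n - 1}$ with~$\C^r$,
and define a unital homomorphism
$\End (\xi_{j, n - 1}) \to \End (\xi_{j, n})$ by
\[
f \mapsto f \oplus \bigl( f (x_{j, n - 1}) \otimes 1_{\eta_j \otimes L_n} \bigr).
\]
Let $V_j$ be the direct limit.
\end{definition}

Since the spaces are connected, the base points have no effect on
the isomorphism classes of the bundles or on the maps in K-theory.
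Transposition shows that $V_j^{\op}$ is obtained by the same construction
with all bundles replaced by their duals.

\begin{lemma}\label{L_Simple}
Each $V_j$ is an infinite dimensional simple separable unital AH~algebra
with a unique tracial state.
\end{lemma}

\begin{proof}
The maps of the system are injective, so $V_j$ is infinite dimensional.
Let $f \in \End (\xi_{j, k})$ be nonzero, with $k \geq j$.
For some $n \geq k$, the image of $f$ in $\End (\xi_{j, n})$
is nonzero at~$x_{j, n}$.
Its image in $\End (\xi_{j, n + 1})$ then vanishes nowhere, so is full.
Thus $V_j$ is simple.
If $f$ is selfadjoint, each map of the system divides
the oscillation of the normalized fiberwise trace of $f$ by $9 j + 1$.
Hence any two tracial states on $V_j$ agree on~$f$.
Existence of a tracial state follows from compactness.
\end{proof}

We need notation for tensor products of these systems.

\begin{notation}\label{N_List}
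A \emph{list} is a set $\Gm$ together with functions
$j \colon \Gm \to \Z_{> 0}$ and $\ep \colon \Gm \to \{ \pm 1 \}$,
such that each set $\Gm_n = \{ i \in \Gm \colon j (i) \leq n \}$ is finite.
Two lists are isomorphic if there is a bijection preserving $j$ and~$\ep$.
We say that $\Gm$ is \emph{$n$-bounded}
if no value of the pair $(j, \ep)$ is taken more than $n$ times on~$\Gm_n$.
In this case, there are only finitely many possibilities for~$\Gm_n$,
up to isomorphism.
We say that $\Gm$ is \emph{bounded}
if it is $n$-bounded for all sufficiently large~$n$.
Set
\[
A (\Gm) = \bigotimes_{i \in \Gm} V_{j (i)}^{(\ep (i))},
\qquad
X_n (\Gm) = \prod_{i \in \Gm_n} X_{j (i), n},
\qquad
\xi_n (\Gm) = \bigotimes_{i \in \Gm_n} \xi_{j (i), n}^{(\ep (i))},
\]
the last tensor product being external.
Then $A (\Gm) = \varinjlim \End (\xi_n (\Gm))$.
\end{notation}

We describe one step of this system.
With $W_n (\Gm) = \prod_{i \in \Gm_n} T_{j (i)}$, we have
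\[
X_n (\Gm) = X_{n - 1} (\Gm) \times W_n (\Gm) \times (\CP^{N_n})^{\Gm_n}.
\]
For $Z \subseteq \Gm_n$, let $\eta_Z$ and $L_Z$
be the external tensor products, over $i \in Z$,
of the bundles $\eta_{j (i)}^{(\ep (i))}$ and $L_n^{(\ep (i))}$.
Let $q_Z \colon X_{n - 1} (\Gm) \to X_{n - 1} (\Gm)$
replace the coordinates indexed by $Z$ with base points.
Then
\begin{equation}\label{Eq_Xi}
\xi_n (\Gm) \cong \bigoplus_{Z \subseteq \Gm_n}
   q_Z^* \bigl( \xi_{n - 1} (\Gm) \bigr) \otimes \eta_Z \otimes L_Z.
\end{equation}
The map of the system acts on K-theory by
\begin{equation}\label{Eq_KMap}
G \mapsto \sum_{Z \subseteq \Gm_n} q_Z^* (G) \cdot [\eta_Z] \cdot [L_Z],
\end{equation}
and the same formula holds after tensoring with $C (\TT)$.

The summand in~(\ref{Eq_Xi}) for $Z = \varnothing$ is $\xi_{n - 1} (\Gm)$.
The summand for $Z = \Gm_n$ is $\om_n (\Gm) \otimes L_{\Gm_n}$, where
\[
\om_n (\Gm) = \C^{\rank (\xi_{n - 1} (\Gm))} \otimes \eta_{\Gm_n}
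\]
is a bundle over the torus $W_n (\Gm)$.
Its rank is
\begin{equation}\label{Eq_R}
R_n (\Gm) = \prod_{i \in \Gm_n} 9 j (i) \bigl( 9 j (i) + 1 \bigr)^{n - j (i)},
\end{equation}
and all other summands have strictly smaller rank.
Letting $\End (\om_n (\Gm))$ act on the summand for $Z = \Gm_n$,
and by zero on the others, gives a homomorphism
\begin{equation}\label{Eq_Iota}
\iota_n \colon \End (\om_n (\Gm)) \to \End (\xi_n (\Gm)).
\end{equation}

\begin{remark}\label{R_Special}
Identify $\Gm_n$ with $\{ 1, \ldots, s \}$,
and let $y_i$ be the first Chern class of the $i$-th copy of~$L_n$.
For $N \leq N_n$, there is a homomorphism
\[
H^* \bigl( (\CP^{N_n})^{\Gm_n} \bigr) \to \Q [y] / (y^{N + 1}),
\qquad
y_i \mapsto \ep (i) 2^i y.
\]
It sends $c_1 (L_Z)$ to $w_Z y$, where $w_Z = \sum_{i \in Z} 2^i$.
These integers are distinct, and $w_{\varnothing} = 0$.
Combine this homomorphism with restriction of $X_{n - 1} (\Gm) \times W_n (\Gm)$
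to either one of its two factors.
The image of $\chi_{\xi_n (\Gm)}$ is then
$\prod_Z U_Z (z - w_Z y)$,
where $U_Z$ is the Chern polynomial of the restriction
of $q_Z^* (\xi_{n - 1} (\Gm)) \otimes \eta_Z$.
The polynomials $U_Z$ do not depend on~$N_n$.
If we restrict to $X_{n - 1} (\Gm)$,
then $U_{\varnothing} = \chi_{\xi_{n - 1} (\Gm)}$.
If we restrict to $W_n (\Gm)$,
then $U_{\Gm_n} = \chi_{\om_n (\Gm)}$.
\end{remark}

\section{The main step}\label{Sec_Main}

We begin with linear algebra.
Let $H$ be a finite dimensional vector space over a field $F$
of characteristic zero.
The \emph{support} of $\Omega \in \bigwedge^p H$
is the smallest subspace $H_0$ such that $\Omega \in \bigwedge^p H_0$.
It is spanned by the contractions of $\Omega$ with $p - 1$ linear functionals.
It follows that if $p \geq 2$
and $\Omega_1, \ldots, \Omega_s \in \bigwedge^p H$ have independent supports,
then the support of their sum is the sum of their supports.
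The following fact is classical.

\begin{lemma}\label{L_Decomp}
Let $p \geq 3$, and let $\Omega_1, \ldots, \Omega_s \in \bigwedge^p H$
be nonzero decomposable elements with independent supports.
Then $\Omega = \sum_i \Omega_i$
determines the set $\{ \Omega_1, \ldots, \Omega_s \}$.
\end{lemma}

\begin{proof}
Let $H_i$ be the support of~$\Omega_i$.
The contractions of $\Omega$ with one linear functional
form the space $\bigoplus_i \bigwedge^{p - 1} H_i$.
Since $p - 1 \geq 2$, an element of this space
with exactly $k$ nonzero components has support of dimension $k (p - 1)$.
So the contractions whose support has dimension at most $p - 1$
form the set $\bigcup_i \bigwedge^{p - 1} H_i$.
Since $F$ is infinite, the spaces $\bigwedge^{p - 1} H_i$
are the maximal linear subspaces of this set.
Thus $\Omega$ determines the subspaces~$H_i$,
and hence its components $\Omega_i \in \bigwedge^p H_i$.
\end{proof}

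\begin{lemma}\label{L_Sign}
Let $\Gm$ and $\Dt$ be lists with $R_n (\Gm) = R_n (\Dt)$,
and let $F$ be an admissible field.
Suppose that there are a homomorphism
$\varphi \colon H^* (W_n (\Gm)) \to H^* (W_n (\Dt)) \otimes F$
and an even element $\ell$ of its codomain such that
\[
e^{\ell u} \varphi \bigl( \ch_u (\om_n (\Gm)) \bigr) = \ch_u (\om_n (\Dt)).
\]
Then $\Gm_n \cong \Dt_n$.
\end{lemma}

\begin{proof}
For $i$ in $\Gm_n$ or~$\Dt_n$, write $\alpha (i)$, $\beta (i)$, $\gamma (i)$
for the three classes of Definition~\ref{D_Eta} on the $i$-th torus.
For $j \leq n$, let $\Gm^j$ and $\Dt^j$
be the sets of indices $i$ with $j (i) = j$.
Divide the equation by the common rank and take logarithms.
The factor $e^{\ell u}$ affects only the coefficient of~$u$.
So~(\ref{Eq_Log}) shows that $\varphi$ sends the three elements
\begin{equation}\label{Eq_Three}
\sum_{i \in \Gm^j} \alpha (i) \beta (i),
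\qquad
\sum_{i \in \Gm^j} \ep (i) \alpha (i) \gamma (i),
\qquad
\sum_{i \in \Gm^j} \beta (i) \gamma (i)
\end{equation}
to the corresponding sums over~$\Dt^j$.

Let $f \colon H^1 (W_n (\Gm)) \otimes F \to H^1 (W_n (\Dt)) \otimes F$
be the $F$-linear map obtained by taking the component of $\varphi$
in degree one, and extend $f$ multiplicatively to the exterior algebras.
The homomorphism $\varphi$ sends $H^1$ to odd elements.
So if $x$ has degree~$p$,
then $f (x)$ is the component of $\varphi (x)$ in degree~$p$.
Since the sums in~(\ref{Eq_Three}) are homogeneous,
$f$ also sends them to the corresponding sums over~$\Dt^j$.

Let $H_j$ and $H_j'$ be the first cohomology groups,
with coefficients in~$F$,
of the products of the tori indexed by $\Gm^j$ and by~$\Dt^j$.
The supports of the three sums over $\Dt^j$ span~$H_j'$,
and they are contained in $f (H_j)$.
Therefore $| \Gm^j | \geq | \Dt^j |$ for all~$j$.
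By~(\ref{Eq_R}) and $R_n (\Gm) = R_n (\Dt)$, equality holds for all~$j$.
So $f$ restricts to an isomorphism from $H_j$ to~$H_j'$.

The sums in~(\ref{Eq_Three}) have degree at least~$4$.
Lemma~\ref{L_Decomp} provides bijections
$\pi, \sigma, \tau \colon \Gm^j \to \Dt^j$ such that
\begin{equation}\label{Eq_Perm}
\begin{split}
f (\alpha (i) \beta (i)) & = \alpha (\pi (i)) \beta (\pi (i)), \\
f (\ep (i) \alpha (i) \gamma (i))
  & = \ep (\sigma (i)) \alpha (\sigma (i)) \gamma (\sigma (i)), \\
f (\beta (i) \gamma (i)) & = \beta (\tau (i)) \gamma (\tau (i)).
\end{split}
\end{equation}
The supports of $\alpha (i) \beta (i)$, $\alpha (i) \gamma (i)$,
and $\beta (i) \gamma (i)$ intersect pairwise in the supports of
$\alpha (i)$, $\beta (i)$, and $\gamma (i)$, which are nonzero.
Hence $\pi = \sigma = \tau$,
and $f$ carries the supports of $\alpha (i)$, $\beta (i)$, $\gamma (i)$
onto those of $\alpha (\pi (i))$, $\beta (\pi (i))$, $\gamma (\pi (i))$.
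So there are $d_1, d_2, d_3 \in F$ such that
\[
f (\alpha (i)) = d_1 \alpha (\pi (i)),
\qquad
f (\beta (i)) = d_2 \beta (\pi (i)),
\qquad
f (\gamma (i)) = d_3 \gamma (\pi (i)).
\]
By~(\ref{Eq_Perm}), we have $d_1 d_2 = d_2 d_3 = 1$
and $d_1 d_3 = \ep (i) \ep (\pi (i))$.
Thus $\ep (i) \ep (\pi (i)) = d_1^2$.
Since $- 1$ is not a square in~$F$, we conclude that $\ep (\pi (i)) = \ep (i)$.
\end{proof}

\begin{definition}\label{D_Incomp}
An ordered pair $(\Gm, \Dt)$ of lists is \emph{incompatible at level~$n$}
if $\Gm_n$ and $\Dt_n$ are nonempty and not isomorphic,
and $R_n (\Gm) \geq R_n (\Dt)$.
\end{definition}

\begin{proposition}\label{P_Top}
Let $(\Gm, \Dt)$ be incompatible at level~$n$,
and let $N_1, \ldots, N_{n - 1}$ be given.
There is a finite test set $\cT$ for $\om_n (\Gm)$
such that the following holds for all sufficiently large~$N_n$.
There is no admissible field $F$ for which $\cT$ has
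a nontrivial formal representation over $H^* (X_n (\Dt)) \otimes F$
lying under $\chi_{\xi_n (\Dt)}$.
\end{proposition}

\begin{proof}
Set $\om = \om_n (\Gm)$.
Choose finite test sets $\cT_1 \subseteq \cT_2 \subseteq \cdots$
whose union is the set of all bundles.
If the statement is false, then for every $N$
there is a formal representation of $\cT_N$ of the forbidden kind
for some value $N_n \geq N$.
Apply the homomorphism of Remark~\ref{R_Special}, restricting to $W_n (\Dt)$,
and then apply Proposition~\ref{P_Split}.
We obtain an admissible field~$F$, a subset $Z \subseteq \Dt_n$,
and a nontrivial formal representation of the set of all bundles
over $H^* (W_n (\Dt)) \otimes F$ which lies under~$U_Z$.

By Lemma~\ref{L_Mult}, there is an integer $k \geq 1$ such that
\[
k R_n (\Gm) = \deg (P_{\om}) \leq \deg (U_Z) \leq R_n (\Dt) \leq R_n (\Gm).
\]
So $k = 1$ and all these numbers are equal.
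This forces $Z = \Dt_n$ and $P_{\om} = U_Z = \chi_{\om_n (\Dt)}$.
The second part of Lemma~\ref{L_Mult}
now supplies the hypothesis of Lemma~\ref{L_Sign}.
Therefore $\Gm_n \cong \Dt_n$, a contradiction.
\end{proof}

The next lemma will be used for the stable rank.
It is a version of Villadsen's Euler class argument.

\begin{lemma}\label{L_Pole}
Let $G_0, \ldots, G_s \in K^0 (X)$,
and let $w_0, \ldots, w_s$ be distinct integers with $w_0 = 0$.
Set $R = H^* (X)_0$.
Suppose that $\chi_{G_0}$ is not a polynomial.
Then for all sufficiently large~$N$, the series
\[
Q = \prod_{r = 0}^s \chi_{G_r} (z - w_r y) \in R [y] ((z^{- 1}))
\]
is not a polynomial in $z$ modulo $y^{N + 1}$.
\end{lemma}

\begin{proof}
The coefficients of $Q$ are polynomials in~$y$,
so it is enough to show that $Q \notin R [y, z]$.
Suppose otherwise.
The equation defining $Q$ then holds in the subring obtained from $R [y, z]$
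by inverting the monic polynomials $z - w_r y$.
Map this ring to $R ((z))$ by setting $y = 1$ and expanding at $z = 0$.
For $r \geq 1$, the image of $\chi_{G_r} (z - w_r y)$ is a power series
whose constant term is $(- w_r)^{\rank (G_r)}$ plus a nilpotent element.
So it is invertible in $R [[z]]$.
It follows that $\chi_{G_0} \in R [[z]]$, contrary to the hypothesis.
\end{proof}

\begin{notation}\label{N_G}
Let $\Gm$ be a list and let $i \in \Gm_k$.
Consider the copy of $T_{j (i)} \times \CP^{N_k}$
which is added to the $i$-th factor at step~$k$.
Let $a$ be the first standard generator of $H^1 (T_{j (i)})$,
and set $y = c_1 (L_k)$.
Multiplying a generator of $K^1 (T_{j (i)})$ by $([L_k] - 1)^{N_k}$
gives a class $g_{k, i} \in K^1 (X_k (\Gm))$ with Chern character $a y^{N_k}$.
Let $t$ be a generator of $K^1 (\TT)$.
For $n \geq k$, let $G_{k, i, n} \in K^0 (\TT \times X_n (\Gm))$
be the image of $k [\xi_k (\Gm)] + t \cdot g_{k, i}$
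under the maps of the system.
\end{notation}

We can now choose the dimensions.

\begin{proposition}\label{P_Choice}
There is a choice of $N_1, N_2, \ldots$ with the following properties.
Let $k \geq 1$, and let $\Gm$ and $\Dt$ be lists
which are $n$-bounded for all $n \geq k$.
\begin{enumerate}
\item\label{P_Choice_1}
If $(\Gm, \Dt)$ is incompatible at level~$k$,
then there are a finite test set $\cT$ for $\om_k (\Gm)$ and $K \geq 1$
such that $\End (\xi_k (\Gm))$ has a $(\cT, K)$-configuration,
but $\End (\xi_n (\Dt))$ does not have one for any $n \geq k$.
\item\label{P_Choice_2}
For $i \in \Gm_k$ and $n \geq k$,
the class $G_{k, i, n}$ is not the class of a vector bundle.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose $N_n$ by induction,
together with a finite set $\mathcal{D}_n$ of triples $(\om, \cT, K)$.
Suppose that this has been done for all $k < n$.
We impose the following conditions on~$N_n$,
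for all $n$-bounded lists $\Gm$ and~$\Dt$.
They involve only $\Gm_n$ and~$\Dt_n$, so there are finitely many of them.
\begin{enumerate}
\item[(a)]
If $(\Gm, \Dt)$ is incompatible at level~$n$,
then the conclusion of Proposition~\ref{P_Top} holds,
for a test set $\cT (\Gm_n, \Dt_n)$ fixed as in that proposition.
\item[(b)]
Let $k < n$ and let $(\om, \cT, K) \in \mathcal{D}_k$.
Suppose that, for some admissible~$F$, there is a formal representation
of $\cT$ over $H^* (X_n (\Dt)) \otimes F$
which is $K$-full for $\chi_{\xi_n (\Dt)}$.
Then the same is true with $n - 1$ in place of~$n$,
possibly for a different admissible field.
\item[(c)]
$N_n \geq n \cdot \rank (\xi_n (\Gm))$.
\item[(d)]
If $k < n$, $i \in \Gm_k$,
and the Chern polynomial of $G_{k, i, n - 1}$ is not a polynomial,
then neither is that of $G_{k, i, n}$.
\end{enumerate}

Each condition holds for all sufficiently large~$N_n$.
For~(a) this is Proposition~\ref{P_Top},
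and for~(c) it is true because the rank does not depend on~$N_n$.
The conclusion in~(b) does not involve~$N_n$.
If the hypothesis in~(b) holds for arbitrarily large~$N_n$,
use Remark~\ref{R_Special}, restricting to $X_{n - 1} (\Dt)$,
and Proposition~\ref{P_Split} with $\cT_N = \cT$ for all~$N$.
The formal representation belonging to $Z = \varnothing$ gives the conclusion.
Otherwise, the hypothesis fails for all large~$N_n$.
For~(d), restrict $W_n (\Gm)$ to a point in~(\ref{Eq_KMap}),
use the homomorphism of Remark~\ref{R_Special},
and apply Lemma~\ref{L_Pole} to the classes
$\rank (\eta_Z) \cdot q_Z^* (G_{k, i, n - 1})$.

Fix $N_n$ satisfying all the conditions.
For each pair in~(a), the projection $\iota_n (1)$ of~(\ref{Eq_Iota})
is full in $\End (\xi_n (\Gm))$.
So we can choose $K$ such that $1 \precsim \iota_n (1)^{\oplus K}$.
Let $\mathcal{D}_n$ consist of the resulting triples
$(\om_n (\Gm), \, \cT (\Gm_n, \Dt_n), \, K)$.
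This completes the induction.

We prove~(\ref{P_Choice_1}), using the triple in $\mathcal{D}_k$
which belongs to $(\Gm_k, \Dt_k)$.
Represent each $E \in \cT$ by a projection
in $M_{\infty} (C (S) \otimes \End (\om_k (\Gm)))$.
The images of these projections under $\id \otimes \iota_k$,
together with $\theta = (\iota_k)_*$,
form a $(\cT, K)$-configuration in $\End (\xi_k (\Gm))$.
Suppose that $\End (\xi_n (\Dt))$ has one, for some $n \geq k$.
Lemma \ref{L_Config}(\ref{L_Config_4}) gives a formal representation
over $H^* (X_n (\Dt))$ which is $K$-full for $\chi_{\xi_n (\Dt)}$.
Apply~(b) at the levels $n, n - 1, \ldots, k + 1$.
We get an admissible field $F$ and a formal representation
over $H^* (X_k (\Dt)) \otimes F$ which is $K$-full for $\chi_{\xi_k (\Dt)}$.
It is nontrivial, since $\chi_{\xi_k (\Dt)}$ has positive degree
and divides $P_{\om}^K$.
This contradicts~(a) at level~$k$.

We prove~(\ref{P_Choice_2}).
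Write $t$ also for the Chern character of~$t$,
and set $r = \rank (\xi_k (\Gm))$.
The Chern character $t a y^{N_k}$ of $t \cdot g_{k, i}$
has degree $2 N_k + 2$ and square zero.
So the Chern polynomial of $G_{k, i, k}$ is
\[
\chi_{\xi_k (\Gm)} (z)^k
  \bigl( 1 - N_k! \, t a y^{N_k} z^{- N_k - 1} \bigr).
\]
By~(c), the exponent $k r - N_k - 1$ is negative.
The coefficient of this power of $z$ is $- N_k! \, t a y^{N_k} \neq 0$.
By~(d) and induction, the Chern polynomial of $G_{k, i, n}$
is not a polynomial for any $n \geq k$.
\end{proof}

\section{Tensor products not isomorphic to their opposite
   algebras}\label{Sec_NotIsoOpp}

From now on, the integers $N_n$ are as in Proposition~\ref{P_Choice}.

\begin{proposition}\label{P_Hom}
Let $\Gm$ and $\Dt$ be nonempty bounded lists.
Suppose that there is a unital homomorphism
from $A (\Gm)$ to an ultrapower of $A (\Dt)$.
Then for all sufficiently large~$k$,
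either $R_k (\Gm) < R_k (\Dt)$ or $\Gm_k \cong \Dt_k$.
\end{proposition}

\begin{proof}
Let $k$ be so large that $\Gm_k$ and $\Dt_k$ are nonempty
and both lists are $n$-bounded for all $n \geq k$.
If the conclusion fails for~$k$, then $(\Gm, \Dt)$ is incompatible at level~$k$.
Let $\cT$ and $K$ be as in Proposition \ref{P_Choice}(\ref{P_Choice_1}).
The algebra $\End (\xi_k (\Gm))$ has a $(\cT, K)$-configuration.
By parts (\ref{L_Config_1}), (\ref{L_Config_3}), and~(\ref{L_Config_2})
of Lemma~\ref{L_Config}, in that order,
so do the ultrapower, the algebra $A (\Dt)$,
and the algebra $\End (\xi_n (\Dt))$ for large~$n$.
This is a contradiction.
\end{proof}

\begin{proposition}\label{P_SR}
Let $\Gm$ be a nonempty bounded list.
Then $A (\Gm)$ has infinite stable rank.
\end{proposition}

\begin{proof}
If a unital \ca~$A$ has finite stable rank,
then for all large~$k$ every element of $K_1 (A)$
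is the class of a unitary in $M_k (A)$.
(See Section~10 of~\cite{Rf}.)
Suppose that this holds for $A = A (\Gm)$.
Choose such a $k$ which is also so large that $\Gm_k$ is nonempty
and $\Gm$ is $n$-bounded for all $n \geq k$.
Let $i \in \Gm_k$.
By continuity of K-theory, there are $n \geq k$
and a unitary $v \in M_k (\End (\xi_n (\Gm)))$
whose class is the image of $g_{k, i}$ in $K^1 (X_n (\Gm))$.
Take the bundle $\xi_n (\Gm)^{\oplus k}$ over $[0, 1] \times X_n (\Gm)$,
and glue its two ends using $v$ or~$v^*$.
The resulting bundles over $\TT \times X_n (\Gm)$
have the classes $k [\xi_n (\Gm)] \pm t \cdot [v]$.
One of these is $G_{k, i, n}$,
contradicting Proposition \ref{P_Choice}(\ref{P_Choice_2}).
\end{proof}

\begin{theorem}\label{T_Main}
There are infinite dimensional simple separable unital AH~algebras
$V_1, V_2, \ldots$ with the following properties.
Let $(m, n)$ and $(m', n')$ be nonzero pairs of bounded sequences
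of nonnegative integers,
and define $A (m, n)$ and $A (m', n')$ by~(\ref{Eq_Amn}).
\begin{enumerate}
\item\label{T_Main_1}
$A (m, n)$ is a simple separable unital AH~algebra with a unique tracial state.
In particular, it is nuclear and stably finite,
and it satisfies the Universal Coefficient Theorem.
\item\label{T_Main_2}
$A (m, n)$ has infinite stable rank.
It does not absorb~$\cZ$, and it does not have strict comparison.
\item\label{T_Main_3}
If each of $A (m, n)$ and $A (m', n')$ has a unital homomorphism
to an ultrapower of the other, then $(m, n) = (m', n')$.
In particular, this holds if the two algebras are isomorphic
or elementarily equivalent.
\item\label{T_Main_4}
If $m + n = m' + n'$ and there is a unital homomorphism
from $A (m, n)$ to an ultrapower of $A (m', n')$, then $(m, n) = (m', n')$.
\item\label{T_Main_5}
If $m = n$, then $A (m, n) \cong A (m, n)^{\op}$.
Otherwise, there is no unital homomorphism
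from $A (m, n)$ to any ultrapower of $A (m, n)^{\op}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the algebras $V_j$ of Definition~\ref{D_V}.
Let $\Gm$ be the list in which $(j, 1)$ occurs $m_j$ times
and $(j, - 1)$ occurs $n_j$ times,
and define $\Dt$ in the same way from $(m', n')$.
These lists are nonempty and bounded,
and $A (m, n) = A (\Gm)$ and $A (m', n') = A (\Dt)$.

Simplicity and uniqueness of the tracial state
pass to minimal tensor products and to direct limits.
So~(\ref{T_Main_1}) follows from Lemma~\ref{L_Simple} and Notation~\ref{N_List}.

The first statement in~(\ref{T_Main_2}) is Proposition~\ref{P_SR}.
A finite simple unital \ca{} which absorbs~$\cZ$ has stable rank one
(Theorem~6.7 of~\cite{Rr2}).
An infinite dimensional simple separable unital nuclear \ca{}
with a unique tracial state and strict comparison absorbs~$\cZ$~\cite{MS}.
This gives the rest of~(\ref{T_Main_2}).

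For~(\ref{T_Main_3}), apply Proposition~\ref{P_Hom} in both directions.
If $k$ is large and $\Gm_k \not\cong \Dt_k$,
we get both $R_k (\Gm) < R_k (\Dt)$ and $R_k (\Dt) < R_k (\Gm)$,
which is absurd.
So $\Gm_k \cong \Dt_k$ for all large~$k$, that is, $(m, n) = (m', n')$.
For the second sentence, use Remark~\ref{R_Ultra}.

In the situation of~(\ref{T_Main_4}),
we have $R_k (\Gm) = R_k (\Dt)$ for all~$k$ by~(\ref{Eq_R}),
so one application of Proposition~\ref{P_Hom} suffices.
Part~(\ref{T_Main_5}) follows from~(\ref{T_Main_4})
and the isomorphism $A (m, n)^{\op} \cong A (n, m)$.
\end{proof}

We record two special cases.

\begin{corollary}\label{C_Powers}
There is a simple separable unital nuclear \ca~$V$
with a unique tracial state such that the algebras
$V^{\otimes m} \otimes (V^{\op})^{\otimes n}$, for $m + n \geq 1$,
are pairwise nonisomorphic and all have infinite stable rank.
In particular, no finite tensor power of $V$
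absorbs~$\cZ$ or is isomorphic to its opposite,
and $V \otimes V \not\cong V \otimes V^{\op}$.
\end{corollary}

\begin{proof}
Take $V = V_1$ in Theorem~\ref{T_Main}.
\end{proof}

\begin{corollary}\label{C_Infinite}
The algebras $\bigotimes_{j = 1}^{\infty} V_j^{(\ep_j)}$,
for $(\ep_j) \in \{ \pm 1 \}^{\Z_{> 0}}$,
are continuum many simple separable unital nuclear \ca{s},
each an infinite tensor product of infinite dimensional simple \ca{s}.
None of them embeds unitally in an ultrapower of another one,
or in an ultrapower of its own opposite.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T_Main}(\ref{T_Main_4}) with $m_j + n_j = 1$ for all~$j$.
\end{proof}

\begin{remark}\label{R_Sharp}
The multiplicities in Theorem~\ref{T_Main} can't be allowed to be infinite.
The algebra $V_j^{\otimes \infty}$ absorbs~$\cZ$ by~\cite{DT}.
By Corollary~D of~\cite{CETWW}, it is therefore isomorphic to its opposite.
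Corollary~\ref{C_Powers} shows that no finite power suffices
in the theorems of \cite{DT} and~\cite{OAI}.
Corollary~\ref{C_Infinite} and Theorem \ref{T_Main}(\ref{T_Main_2})
show that these theorems fail for infinite products of different factors,
even if the factors are simple and nuclear.
\end{remark}

\section{Open questions}\label{Sec_Probs}

\begin{question}\label{Q_ZStable}
Is every simple separable nuclear \ca{} which absorbs~$\cZ$
isomorphic to its opposite algebra?
\end{question}

A unital counterexample would fail the Universal Coefficient Theorem.

\begin{question}\label{Q_RR0}
Is there a simple separable unital nuclear stably finite \ca{}
with real rank zero which is not isomorphic to its opposite algebra?
\end{question}

Theorem~\ref{T_Main} compares only factorizations
whose factors come from a fixed family.

\begin{question}\label{Q_Prime}
Can $V_j$ be written as a tensor product
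of two infinite dimensional simple \ca{s}?
If not, does $V_1 \otimes V_2$ have essentially only one such factorization?
\end{question}

The proof of Proposition~\ref{P_Top} compares ranks exactly,
so depends on homomorphisms being unital.

\begin{question}\label{Q_Morita}
Does the Morita equivalence class of $A (m, n)$ determine $m$ and~$n$?
\end{question}

\end{document}
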